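\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\codim}{codim}

\title[Endpoint Fourier extension]{Endpoint Fourier extension estimates for Parsell--Vinogradov manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
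Let $n\ge2$, $k\ge3$, $A=\binom{n+k}{n+1}$ and $p_c=n+A$. We prove that the Fourier extension operator of the $n$-dimensional Parsell--Vinogradov manifold of degree $k$ maps $L^{p_c/n}(\R^n)$ to weak $L^{p_c}$. It follows that on the unit cube the operator is bounded from $L^q$ to $L^p$ if and only if $p>p_c$ and $1/q+A/p\le1$. This solves the restriction problem for these manifolds, including the critical line and the endpoint, and extends the theorems of Drury and Bak--Oberlin--Seeger from the moment curve to every dimension. The proof combines an affine broad--narrow decomposition with a multilinear estimate that assumes only linear general position.
\end{abstract}

\maketitle

\section{Introduction}

The restriction problem for a submanifold of $\R^N$, parametrized by a map $\Phi$, asks for the exponents $p,q$ such that
\begin{equation}\label{ext}
\Big\|\int_{[0,1]^n}f(x)\,e(y\cdot\Phi(x))\,dx\Big\|_{L^p(\R^N,dy)}\le C\|f\|_{L^q([0,1]^n)},
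\end{equation}
where $e(t)=e^{2\pi it}$. In high codimension the full answer is known in few cases. The basic one is the moment curve $\Phi(x)=(x,\dots,x^k)$. Drury \cite{Dr} proved \eqref{ext} in the sharp range $p>1+\frac{k(k+1)}2$, $\frac1q+\frac{k(k+1)}{2p}\le1$. For $k\ge3$, Bak, Oberlin and Seeger \cite{BOS} obtained a weak-type bound at the endpoint.

The analogue in $n$ variables is the Parsell--Vinogradov manifold
\[
\Phi(x)=(x^\alpha)_{1\le|\alpha|\le k},\qquad N=\binom{n+k}{k}-1 .
\]
For $k=2$, the problem was solved by Bak and Lee \cite{BL} and by Oberlin \cite{Ob}, after Mockenhaupt \cite{Mo} had treated $q=\infty$. For $n\ge2$ and $k\ge3$ much less has been published. Put
\[
A=A_{n,k}=\binom{n+k}{n+1},\qquad p_c=n+A,\qquad q_c=\frac{p_c}{n}.
\]
Basu, Guo, Zhang and Zorin-Kranich \cite{BGZZ} proved \eqref{ext} when $n=2$, $q=\infty$ and $p>2\lceil p_c/2\rceil$. Bi and Sun \cite{BS} showed that \eqref{ext} fails for $p<p_c$ in every dimension.

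\subsection{Statement of the main result}
We identify $y\in\R^N$ with the polynomial $P=y\cdot\Phi$, and $\R^N$ with the space $\PP$ of real polynomials of degree at most $k$ modulo constants. Write
\[
Ef(P)=\int_{\R^n}f(x)\,e(P(x))\,dx .
\]
An affine map $\tau$ of $\R^n$ acts on $\PP$ by $P\mapsto P\circ\tau$, with determinant $(\det\tau)^A$. From now on $n\ge2$ and $k\ge3$.

\begin{theorem}\label{thm:main}
We have
\[
\|Ef\|_{L^{p_c,\infty}(\R^N)}\le C_{n,k}\|f\|_{L^{q_c,p_c}(\R^n)} .
\]
In particular $E$ is of weak type $(q_c,p_c)$. The space $L^{p_c,\infty}$ cannot be replaced by $L^{p_c,r}$ with $r<\infty$, and $L^{q_c,p_c}$ cannot be replaced by $L^{q_c,r}$ with $r>p_c$.
\end{theorem}

\begin{theorem}\label{thm:range}
Let $1\le p,q\le\infty$. The estimate \eqref{ext} holds if and only if
\[
p>p_c\qquad\text{and}\qquad \frac1q+\frac Ap\le1 .
\]
If $p>p_c$ and $\frac1q+\frac Ap=1$, it holds with $[0,1]^n$ replaced by $\R^n$.
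\end{theorem}

The main step is a multilinear estimate. We say that closed balls in $\R^n$ are in \emph{general position} if no hyperplane meets $n+1$ of them. Set
\[
s=\lfloor A/2\rfloor .
\]

\begin{theorem}\label{thm:multi}
There is $\eta=\eta(n,k)\in(0,1)$ with the following property. If $B_1,\dots,B_s$ are in general position, $F_i\subset B_i$ and $|f_i|\le\one_{F_i}$, then
\[
\int_{\PP}\prod_{i=1}^s|Ef_i|^2\le C\prod_{i=1}^s|F_i|^\eta ,
\]
where $C$ depends only on $n$, $k$ and the balls.
\end{theorem}

The total exponent $2s$ lies at least $n$ below $p_c$. This gap pays for the $n$ parameters of a slab, and it is what produces the sharp value of $q$. The balls may be centred on a curve or a quadric, so the usual transversality hypotheses are not available.

To prove Theorem \ref{thm:multi} we consider the set of phases that have a large stationary set in every ball. We bound its measure by the volume of a tangent body at a generic point (Section \ref{sec:tangent}). We estimate this volume by filtering $\PP$ according to the order of vanishing at $n+1$ stationary points, chosen at random (Section \ref{sec:volume}). Theorem \ref{thm:main} is deduced in Section \ref{sec:proof}.

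Several ideas come from earlier work. The use of o-minimality to bound an oscillatory integral by a level set is due to \cite{BGZZ}, and Lemma \ref{lem:stat} refines that argument. The vector fields in Section \ref{sec:volume} are modelled on those of Gressman \cite{Gr}. The filtration is in the spirit of the Horace method of polynomial interpolation \cite{AH}. Lemma \ref{lem:broad} is an affine version of the Bourgain--Guth decomposition \cite{BG}. Lemma \ref{lem:local} plays the role that the essential orthogonality of rotated boxes plays in \cite{BS}.

\subsection{The constant density and Tarry's problem}
Determining when $E\one_{[0,1]^n}\in L^p$ is the convergence problem for the singular integral in Tarry's problem. It was solved for $n=1$ in \cite{AKC}, for $k=2$ in \cite{Mo} and for $n=2$ in \cite{BGZZ}. Applied to this one function, our results give the order of its distribution function.

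\begin{corollary}\label{cor}
For small $\lambda>0$ we have $|\{|E\one_{[0,1]^n}|>\lambda\}|\sim\lambda^{-p_c}$.
\end{corollary}

In particular, the exponent $p_c$ in the uniqueness theorem of \cite{BS} cannot be increased.

\section{Construction of the tangent body}\label{sec:tangent}

In this section and the next, $B_1,\dots,B_s$ are fixed balls in general position. Implicit constants may depend on them and on a small number $\eps>0$. The constants in $O(\eps)$ depend only on $n$ and $k$.

\emph{Definable} means definable in the o-minimal structure $\R_{\mathrm{an},\exp}$ \cite{DMM}. We use the following standard facts \cite{vdD}.
\begin{itemize}
\item In a definable family, subsets of $\R$ have boundedly many components, and functions of one variable have boundedly many intervals of continuity and monotonicity.
\item Choices can be made definably.
\item For each $m$, a definable function is $C^m$ off a closed null set.
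\end{itemize}
We also use that the integral of a bounded semialgebraic function over a bounded semialgebraic set is a definable function of the parameters \cite{CLR,CM}. All objects below belong to definable families that do not depend on $R$.

\subsection{Stationary sets}
Let $R$ be a large power of $2$. We write $|P|\sim R$ for $R\le|P|<2R$, and normalize $P(0)=0$. If $k=3$, put
\[
S_i(P)=\{x\in B_i:|\nabla P(x)|\le1\}.
\]

Suppose that $k\ge4$. Let $C_0=N+2$, $L=\lceil(C_0+1)/\eps\rceil$ and $M=L+k+2$. Let $\psi$ be the $M$-th derivative of a nonzero, nonnegative, piecewise polynomial $C^{2M+1}$ function supported in $[-\frac14,\frac14]$. Then $\hat\psi(1)\ne0$, and $\psi^{(l)}$ is compactly supported and $C^1$ for $-M\le l\le M$. Put
\[
G_i(P,\mu)=\int_{B_i}\psi(P(y)-\mu)\,dy,\qquad g_i(P)=\max_\mu|G_i(P,\mu)| ,
\]
and choose a maximizer $\mu_i=\mu_i(P)$ definably.

Let $r_j=R^{-j\eps}$ for $0\le j\le L$. Fix a nonnegative, piecewise polynomial $C^{M+1}$ function of integral one supported in the unit ball. Let $\chi_j$ be the convolution of its $L^1$-normalized dilates at the scales $r_j,\dots,r_L$. It is supported in $B(0,2r_j)$. Set
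\[
W_j(z)=\int_{B_i}\psi(P(y)-\mu_i)\,\chi_j(z-y)\,dy .
\]

\begin{definition}
For $k\ge4$, $S_i(P)$ is the set of $x\in B_i$ such that $|P(x)-\mu_i|\le1$ and, for every $0\le j\le L$, there is $z\in B(x,2r_j)$ with $|W_j(z)|\ge R^{-C_0}$.
\end{definition}

\begin{lemma}\label{lem:stat}
For $k\ge4$ we have $|E\one_{B_i}(P)|\lesssim g_i(P)\lesssim|S_i(P)|+R^{-C_0}$.
\end{lemma}

\begin{proof}
We have $\int e(\mu)G_i(P,\mu)\,d\mu=\hat\psi(1)E\one_{B_i}(P)$. The function $G_i(P,\cdot)$ has compact support and boundedly many intervals of monotonicity. Integration by parts gives the first inequality.

Define $S^j$ like $S_i(P)$, but with the second condition imposed only at indices at least $j$. We claim that
\[
|W_j|\lesssim\one_{S^j}*\chi_j+R^{-C_0}.
\]
This is clear for $j=L+1$ if $\chi_{L+1}$ is the Dirac mass. The claim for $j+1$ gives $|W_j|\lesssim\one_{S^{j+1}}*\chi_j+R^{-C_0}$. If $|W_j(z)|<R^{-C_0}$, there is nothing to prove at $z$. Otherwise $S^{j+1}$ and $S^j$ agree on $B(z,2r_j)$. The claim follows by downward induction. Since $g_i(P)=|\int W_0|$, the lemma follows.
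\end{proof}

Put $m=1$ if $k=3$, and $m=2$ if $k\ge4$.

\begin{proposition}\label{prop:key}
There is $\sigma=\sigma(n,k)\in(0,1)$ such that the following holds if $\eps$ is small. If $\FF\subset\{|P|\sim R\}$ belongs to a fixed definable family and $|S_i(P)|\gtrsim\delta_i\ge R^{-N-1}$ for all $P\in\FF$ and all $i$, then
\[
|\FF|\prod_{i=1}^s\delta_i^{\,m}\lesssim R^{-\sigma}.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:multi}, assuming Proposition \ref{prop:key}]
Let $\Sigma(x)=\sum_i\Phi(x_i)$ on $\prod B_i$. Then $\prod Ef_i$ is the Fourier transform of the push-forward $\Sigma_*(\otimes f_i)$.

Let $k\ge4$. Split $\{|P|\sim R\}$ according to the dyadic sizes of the $g_i$. The part where some $g_i<R^{-N-1}$ is negligible. Lemma \ref{lem:stat} and Proposition \ref{prop:key} give
\[
\int_{|P|\sim R}\prod|E\one_{B_i}|^2\lesssim R^{-\sigma/2}.
\]
By Sobolev embedding, $\nu=\Sigma_*(\otimes\one_{B_i})$ belongs to $L^r$ for some $r=r(n,k)>2$. The function $\Sigma_*(\otimes f_i)$ is dominated by $\nu$ and has $L^1$ norm at most $\prod|F_i|$. The theorem follows from H\"older's inequality and Plancherel's theorem.

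Let $k=3$. In the same way,
\begin{equation}\label{cubic}
\int_{|P|\sim R}\prod|S_i(P)|\,dP\lesssim R^{-\sigma/2}.
\end{equation}
Let $\mathcal J=\det(D\Sigma\,D\Sigma^{t})^{1/2}$. Then $\mathcal J(x)^{-1}\sim|\{P:\max_i|\nabla P(x_i)|\le1\}|$, so $\mathcal J\ne0$ almost everywhere by \eqref{cubic}. The regular parts of the fibres of $\Sigma$ are bounded semialgebraic manifolds of bounded complexity, so they have bounded volume. The coarea formula and the Cauchy--Schwarz inequality give
\[
\int\prod|Ef_i|^2\lesssim\int_{\prod F_i}\frac{dx}{\mathcal J}\lesssim\int_\PP\prod|F_i\cap S_i(P)|\,dP
\lesssim\sum_R\min\Big(R^{-\sigma/2},R^N\prod|F_i|\Big).
\]
This is bounded by a positive power of $\prod|F_i|$.
\end{proof}

\subsection{Generic points}
Suppose that Proposition \ref{prop:key} fails along a sequence $R\to\infty$, so that $|\FF|\ge R^{-1}$. Everything now depends on $R$. Fix a nonprincipal ultrafilter on the sequence, and take all limits along it. For a scalar or vector quantity $g$, put
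\[
\ord g=\lim\frac{\log|g|}{\log R}\in[-\infty,\infty].
\]

\begin{lemma}\label{lem:param}
There are definable maps $P(v)\in\FF$ and $x_i(v,u_i)\in S_i(P(v))$, for $v\in(0,1)^N$ and $u_i\in(0,1)^n$, injective in $v$ and in $u_i$ respectively, with constant Jacobians
\[
|\det\partial_vP|\ge R^{-o(1)}|\FF|,\qquad|\det\partial_{u_i}x_i|\ge R^{-o(1)}\delta_i .
\]
\end{lemma}

\begin{proof}
Let $\Omega\subset[-2R,2R]^d$ be definable, with $|\Omega|\ge R^{-O(1)}$. Its fibres in the last variable have boundedly many components. So for some dyadic $\ell_d$, the base points whose fibre contains an interval of length $\ell_d$ form a set $\Omega'$ with $\ell_d|\Omega'|\gtrsim|\Omega|/\log R$. Induction and definable choice give a map $(0,1)^d\to\Omega$ of the form
\[
z_l=\zeta_l(t_1,\dots,t_{l-1})+\ell_lt_l,\qquad \prod\ell_l\gtrsim|\Omega|/(\log R)^d .
\]
Apply this to each $S_i(P)$. After shrinking $\FF$ by a power of $\log R$, the lengths do not depend on $P$. Then apply it to $\FF$.
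\end{proof}

Consider the functions of $(v,u_1,\dots,u_s)$ that can be defined by first-order formulas from the objects introduced so far. There are countably many. We call them \emph{tame}. Their partial derivatives are tame.

\begin{lemma}\label{lem:tame}
There is a point $(v,u_1,\dots,u_s)$, independent of $R$, at which every tame function $g$ is differentiable to every order and
\begin{equation}\label{tame}
\ord\partial g\le\ord g\qquad\text{whenever }\ord g<\infty .
\end{equation}
Here $\partial$ is any partial derivative.
\end{lemma}

\begin{proof}
Fix $g$ and an integer $C$. On each coordinate line, $\operatorname{arcsinh}(R^Cg)$ has variation $O(\log R)$ on the set where $|g|\le R^C$. Hence the set where
\[
|g|\le R^C\quad\text{and}\quad|\partial g|>(\log R)^3(|g|+R^{-C})
\]
has measure $O((\log R)^{-2})$. This is summable over dyadic $R$. By the Borel--Cantelli lemma, almost every point has the required property.
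\end{proof}

From now on all quantities are evaluated at this point, after any differentiation.

\begin{definition}
The \emph{tangent body} $T\subset\PP$ is the set of polynomials $Q=DP$, where $D=\sum_lt_l\partial_{v_l}$ with constants $t_l\in[-1,1]$.
\end{definition}

By \eqref{tame}, $\ord Dg\le\ord g$ for such $D$. Since $Q$ may depend on $R$ arbitrarily, bounds for orders are uniform over $Q\in T$. Put
\[
h_i=-\ord\det\partial_{u_i}x_i .
\]
Then $\ord|\FF|\le\ord|T|$, $\ord\delta_i\le-h_i$ and $h_i\le N+1$. The standard sublevel set estimate for polynomials gives $|S_i(P)|\lesssim R^{-1/k}$, so $h_i\ge1/k$. Therefore Theorem \ref{thm:vol} below gives
\[
\ord\Big(|\FF|\prod\delta_i^m\Big)\le-\gamma s/k+O(\eps).
\]
This is a contradiction if $\sigma$ and $\eps$ are small, and Proposition \ref{prop:key} follows.

\section{Volume estimates}\label{sec:volume}

\begin{theorem}\label{thm:vol}
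There is $\gamma=\gamma(n,k)>0$ such that
\[
\ord|T|\le(m-\gamma)\sum_{i=1}^sh_i+O(\eps).
\]
\end{theorem}

\subsection{Random flags}\label{sec:flags}
Choose $n+1$ of the points $x_1,\dots,x_s$ and call them $a_0,\dots,a_n$. They form a uniformly nondegenerate simplex, with barycentric coordinates $\ell_0,\dots,\ell_n$. For $1\le j\le n$, let $\CC_j$ be the space of forms of degree $k$ in $\ell_j,\dots,\ell_n$. Its elements are homogeneous of degree $k$ about each of $a_0,\dots,a_{j-1}$. We obtain a filtration
\[
\PP=\CC_0\supset\CC_1\supset\dots\supset\CC_n\supset\CC_{n+1}=0 .
\]
The quotient $\CC_j/\CC_{j+1}$, which we call \emph{level $j$}, records the $(k-1)$-jet at $a_j$. We refine it by the order of vanishing at $a_j$. The graded piece of degree $\nu\le k-1$ is the space of forms of degree $\nu$ on $\R^n/V_j$, where
\[
V_j=\operatorname{span}\{a_l-a_j:l<j\}.
\]
At level $0$ the constant term is absent. For any filtration $(\mathcal U_l)$, the volume of the symmetric convex body $T$ is at most a constant times the product of the volumes of the images of $T\cap\mathcal U_l$ in $\mathcal U_l/\mathcal U_{l+1}$.

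Below we attach to each point $x_i$ an orthonormal frame $Y_1,\dots,Y_n$ and weights $w_1\ge\dots\ge w_n\ge w_{n+1}=0$. For $1\le c\le n$, let $L_c$ be the span of $\lim Y_{c+1},\dots,\lim Y_n$. Using the frame at $a_j$, put
\[
c_j=\codim(L_c+\lim V_j).
\]
Select a basis of $\R^n/\lim V_j$ greedily from $\lim Y_n,\lim Y_{n-1},\dots$. This gives a set $J$ of $n-j$ indices such that $(Y_l)_{l\in J}$ is a uniformly nondegenerate basis of $\R^n/V_j$, and $|J\cap[1,c]|=c_j$ for every $c$.

Our bounds at level $j$ will be linear combinations of the gaps $w_c-w_{c+1}$ at $a_j$. We call the coefficient of $w_c-w_{c+1}$ the \emph{cost}. For example, $\sum_lw_l$ has cost $c$, the sum $\sum_{l\in J}w_l$ has cost $c_j$, and $\max_{l\in J}w_l$ has cost $\one_{c_j>0}$.

Now choose $a_0,\dots,a_n$ uniformly at random. Each $a_j$ is uniformly distributed. Given $a_j$, the points $a_0,\dots,a_{j-1}$ begin a random ordering of the other points. So we may average the bounds as follows. Fix one point $x_i$ and one $c$, order the other points at random, and let $c_j$ be the codimension of the flat spanned by $\lim x_i+L_c$ and the limits of the first $j$ of them. It suffices to prove that
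\begin{equation}\label{goal}
\mathbb E\sum_{j=0}^n(\text{cost of level }j)<msc .
\end{equation}
Indeed, the expected total is then at most $(m-\gamma)\sum_i\sum_lw_l(x_i)$.

We have $c_0=c$ and $c_n=0$, and each step lowers $c_j$ by at most one. Call $j$ a \emph{repeat at $a$} if $c_{j+1}=c_j=a\ge1$. Throughout, put
\[
b=n-c .
\]

\begin{lemma}\label{lem:repeat}
Take $s'\ge n+1$ points, no $n+1$ in a hyperplane, and a flat of codimension $c$ through one of them. Adjoin the other points in random order. For each $1\le a\le c$, the expected number of repeats at $a$ is at most $b/(s'-n+1)$.
\end{lemma}

\begin{proof}
When the codimension first equals $a$, the flat contains at most $n-a+1$ of the points. At least $1+c-a$ of these have been used. So at most $b$ unused points lie in the flat, and at least $s'-n$ lie outside. A given point inside precedes all points outside with probability at most $1/(s'-n+1)$.
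\end{proof}

\subsection{The case $k=3$}
At $x=x_i$, let $H=\nabla^2P(x)$. Choose orthonormal eigenvectors $Y_l$ definably, with eigenvalues $\lambda_l$ of decreasing modulus. Put $w_l=\max(0,\ord\lambda_l)$ and $h_i^*=\sum_lw_l$. Let $\mathcal E$ be the ellipsoid with semi-axes $R^{-w_l}Y_l$.

Since $|\nabla P(x)|\le1$, \eqref{tame} gives $\ord(H\partial_{u_i}x)\le0$. So the parallelepiped $\Pi=\partial_{u_i}x\,[-1,1]^n$ lies in $R^{o(1)}\mathcal E$, and $h_i^*\le h_i$. Likewise, for $Q=DP\in T$,
\begin{equation}\label{grad}
\ord\big(\nabla Q(x)+H\,Dx\big)\le0,\qquad\text{so}\qquad\ord\big(Y_l\cdot\nabla Q(x)\big)\le w_l .
\end{equation}

\emph{Terms of degree at most one.} At level $0$ they have cost $c$, by \eqref{grad}. Let $j\ge1$ and $Q\in\CC_j$. By Euler's identity about $a_0$, the $1$-jet of $Q$ at $a_j$ is determined by $\nabla Q(a_j)$. This vector annihilates $V_j'=\operatorname{span}\{a_l-a_0:l<j\}$. Selecting a basis of $\R^n/V_j'$ as above, we find that the cost is $c_j'=\codim(L_c+\lim V_j')$.

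The sequence $c_1',c_2',\dots$ is the process of Lemma \ref{lem:repeat} for the $s-1$ points other than $x_i$, started from $\lim a_0+L_c$. Hence
\[
\mathbb E\sum_{j\ge1}c_j'\le\frac{c(c+1)}2\Big(1+\frac b{s-n}\Big).
\]

\emph{Quadratic terms.} Let $Q=DP\in T\cap\CC_j$ have $\nabla Q(x)=0$ at $x=a_j=x_i$. By \eqref{grad}, $Dx\in R^{o(1)}\mathcal E$. This set is covered by $R^{h_i-h_i^*+o(1)}$ translates of $\Pi$.

Let $Q$ be the difference of two such polynomials belonging to the same translate. Then $Q=D'P$, where $D'$ is a bounded combination of derivatives in $v$ and $u_i$ with $D'x=0$. Thus $\nabla^2Q(x)=D'H$. Differentiating $H=\sum\lambda_lY_lY_l^{t}$ gives
\[
\ord\nabla^2Q(x)(Y_l,Y_{l'})\le\max(w_l,w_{l'}).
\]
So the quadratic piece contributes $h_i-h_i^*$, plus a term of cost
\[
c_j(d-c_j)+\tfrac12c_j(c_j+1),\qquad d=n-j .
\]

To sum these costs, put $U(d,a)=\frac12a(a+1)(d-a)+\frac16a(a+1)(a+2)$. The cost equals $U(d,c_j)-U(d-1,c_{j+1})$, except at a repeat at $a$, where it is larger by $a(d-a)\le ab$. By Lemma \ref{lem:repeat}, the expected sum is at most
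\[
\frac{c(c+1)(c+3b+2)}6+\frac{c(c+1)}2\cdot\frac{b^2}{s-n+1}.
\]

Therefore \eqref{goal} follows from
\begin{equation}\label{ineq3}
1+\frac{(c+1)(c+3b+5)}6+\frac{(c+1)b(b+1)}{2(s-n)}<s .
\end{equation}
We have $s\ge(n+1)(n+4)/4$, so $s-n\ge(n^2+n+4)/4$. Also
\[
2(c+1)(b+1)\le(n+2)^2/2<n^2+n+4 .
\]
So the third term in \eqref{ineq3} is at most $b$, with strict inequality if $b\ge1$. Moreover,
\[
12\Big(s-1-\frac{(c+1)(c+3b+5)}6-b\Big)\ge c^2+3c+3b(b-1)-10 .
\]
If $n\ge3$, the right side is nonnegative, and it is positive when $b=0$. If $n=2$, then $s=5$, we may add $6$ to the right side, and the same conclusion holds. This proves \eqref{ineq3}.

Finally, the terms $h_i-h_i^*$ occur at $n$ levels, so they contribute $\frac ns\sum_i(h_i-h_i^*)$ on average. As $n<s$, Theorem \ref{thm:vol} follows for $k=3$.

\subsection{The case $k\ge4$}
At $x=x_i$, a definable singular value decomposition of $\partial_{u_i}x$ gives tame unit vector fields $X_1,\dots,X_n$ in the variables $u_i$ such that
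\[
X_lx=\rho_lY_l,\qquad\rho_1\le\dots\le\rho_n,
\]
with the $Y_l$ orthonormal. Put $w_l=-\ord\rho_l$. Then $w_l\ge0$ and $\sum_lw_l=h_i$. By \eqref{tame}, the $X_l$ do not increase orders. They annihilate the coefficients of $P$ and of every $Q\in T$, the number $\mu_i$, and the other points.

Since $|P(x)-\mu_i|\le1$, we have $\ord\nabla P(x)\le w_1$. Apply $X_l$ to the identity
\[
Q(x)=D\mu_i+D\big(P(x)-\mu_i\big)-Dx\cdot\nabla P(x).
\]
This gives $\ord X_l(Q(x))\le w_1$, so $\ord\nabla Q(x)\le2w_1$ for $Q\in T$. By Euler's identity about $a_0$,
\begin{equation}\label{vertex}
\ord Q(a_j)\le2w_1\qquad\text{for }Q\in T\cap\CC_j,\ j\ge1 .
\end{equation}

For a polynomial $Q$, let $\lambda(Q)$ be the supremum of $\ord X_{l_1}\cdots X_{l_\nu}(Q(x))$ over all words, including the empty one. It is at most the order of the coefficient vector of $Q$. The next lemma is where oscillation is used.

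\begin{lemma}\label{lem:cone}
Let $1\le j\le n-1$, $x=a_j$ and $\omega=\max_{l\in J}w_l$. If $Q\in T\cap\CC_j$ and $Q(x)=0$, then $\lambda(Q)\le\omega+O(\eps)$.
\end{lemma}

\begin{proof}
The vectors $x-a_l$ for $l<j$, together with $Y_l$ for $l\in J$, form a uniformly nondegenerate basis. So each coordinate vector is a combination of them, with tame coefficients of order at most $0$. We have
\[
(x-a_l)\cdot\nabla Q(x)=kQ(x),\qquad Y_l\cdot\nabla Q(x)=\rho_l^{-1}X_l(Q(x))
\]
identically in $u_i$. The Leibniz rule shows that a first derivative of $Q$ has $\lambda\le\lambda(Q)+\omega$. Derivatives of $Q$ are again homogeneous about $a_0,\dots,a_{j-1}$. Hence
\begin{equation}\label{markov}
\lambda(\partial^\alpha Q)\le\lambda(Q)+|\alpha|\omega .
\end{equation}

Fix one of the scales $r=R^{-\theta}$ in the definition of $S_i(P)$, with kernel $\chi$. Choose the corresponding point $z\in B(x,2r)$ definably. For $\iota=(\beta,\beta',l)$ with $|\iota|=|\beta|+|\beta'|+|l|\le M$, put
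\[
W^\iota=\int_{B_i}\psi^{(l)}(P(y)-\mu_i)\;r^{|\beta|}(\partial^\beta\chi)(z-y)\Big(\frac{y-z}r\Big)^{\beta'}dy .
\]
These functions are tame and bounded, and $\ord W^0\ge-C_0$. Choose $\iota$ to maximize $\ord W^\iota-\eps|\iota|$. Then $|\iota|\le C_0/\eps$. So every index $\iota'$ within distance $k+2$ of $\iota$ is allowed, and
\[
\ord(W^{\iota'}/W^\iota)\le O(\eps).
\]

Differentiate $W^{(\beta,\beta',l-1)}$ in a variable $v_\nu$, and write $Q_\nu=\partial_{v_\nu}P$. By \eqref{tame}, the result has order at most $\ord W^\iota+O(\eps)$. The terms coming from the motion of $z$ have order at most $\ord W^\iota+\theta+O(\eps)$. The remaining term is the integral defining $W^\iota$, with the extra factor $Q_\nu(y)-\partial_{v_\nu}\mu_i$. Expand $Q_\nu$ about $x$ and divide by $W^\iota$. We obtain
\[
\ord\Big(Q_\nu(x)-\partial_{v_\nu}\mu_i+\sum_{\alpha\ne0}\xi_\alpha r^{|\alpha|}\partial^\alpha Q_\nu(x)\Big)\le\theta+O(\eps),
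\]
where the $\xi_\alpha$ are tame, independent of $\nu$, and of order at most $O(\eps)$.

The expression in parentheses is tame, so the bound survives any word in the $X_l$. A nonempty word removes $\mu_i$. Now take the combination of the $Q_\nu$ that gives $Q$ modulo constants. Using $Q(x)=0$ and \eqref{markov}, we get for $\theta>\omega$
\[
\lambda(Q)\le O(\eps)+\max\big(\theta,\ \lambda(Q)+\omega-\theta\big).
\]
Since $\omega\le N+1$, we can choose $\theta$ to exceed $\omega$ by a sufficiently large bounded multiple of $\eps$. Then the second alternative is impossible unless $\lambda(Q)=-\infty$.
\end{proof}

If $Q$ vanishes to order $\nu$ at $x$, then
\[
X_{l_1}\cdots X_{l_\nu}(Q(x))=\rho_{l_1}\cdots\rho_{l_\nu}\nabla^\nu Q(x)(Y_{l_1},\dots,Y_{l_\nu}).
\]
In $d=n-j$ variables there are $A_{d-1,k}-1$ monomials of degrees $1,\dots,k-1$. The exponents of a given variable in them add up to $A_{d,k-1}$. By \eqref{vertex} and Lemma \ref{lem:cone}, up to an error $O(\eps)$, level $j\ge1$ has cost
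\begin{equation}\label{costj}
2+(A_{d-1,k}-1)\one_{c_j>0}+A_{d,k-1}c_j .
\end{equation}
At level $0$ we need a better bound.

\begin{lemma}\label{lem:zero}
Level $0$ has cost $A_{n,k-1}c+Z$, where
\[
Z=c\binom{b+k-2}{k-2}+\binom{b+k-2}{k-1}.
\]
\end{lemma}

\begin{proof}
Let $x=a_0$ and $X^\alpha=X_n^{\alpha_n}\cdots X_1^{\alpha_1}$. Consider the formal chart
\[
\phi(y)=\sum_\alpha\frac{y^\alpha}{\alpha!}X^\alpha x .
\]
Exponentials of derivations are ring homomorphisms. So $Q\circ\phi=\sum y^\alpha X^\alpha(Q(x))/\alpha!$ for every polynomial $Q$ whose coefficients are independent of $u_i$. We work modulo terms of degree $k$, and discard constant terms of scalar series. The map $Q\mapsto Q\circ\phi$ on $(k-1)$-jets has determinant $(\rho_1\cdots\rho_n)^{A_{n,k-1}}$, up to sign. This accounts for the cost $A_{n,k-1}c$. It remains to bound the volume of $\{Q\circ\phi:Q\in T\}$.

For $\alpha\ne0$, let $w_\alpha=w_l$, where $l$ is the least index with $\alpha_l>0$. Put $w_\alpha=0$ for $\alpha=0$. The field $X_l$ is applied first in $X^\alpha$, so $\ord X^\alpha x\le-w_\alpha$. Call a vector-valued series \emph{admissible} if its coefficient of $y^\alpha$ has order at most $-w_\alpha$ for every $\alpha$. By \eqref{tame}, $D\phi$ is admissible. For $Q=DP$,
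\[
Q\circ\phi=D(P\circ\phi)-D\phi\cdot(\nabla P\circ\phi).
\]
The nonconstant coefficients of $P\circ\phi$ and $D(P\circ\phi)$ have order at most $0$. The coefficients of $\nabla P\circ\phi$ have order at most $w_1$.

For $|\alpha|\le k-2$ and $1\le l\le n$, put
\[
\Theta_{\alpha,l}=R^{-(w_\alpha-w_l)_+}\,y^\alpha\,\partial_{y_l}\phi .
\]
Its coefficient of $y^{\alpha+\beta}$ has order at most
\[
-(w_\alpha-w_l)_+-\max(w_\beta,w_l)\le-w_{\alpha+\beta},
\]
so it is admissible. Its lowest term is $R^{-\max(w_\alpha,w_l)+o(1)}y^\alpha Y_l$. Its product with $\nabla P\circ\phi$ is $R^{-(w_\alpha-w_l)_+}y^\alpha\partial_{y_l}(P\circ\phi)$, whose coefficients have order at most $0$.

Now reduce $D\phi$ one degree at a time, for $|\alpha|\le k-2$. Write the current coefficient of $y^\alpha$ as a point of the lattice generated by the lowest coefficients of $\Theta_{\alpha,1},\dots,\Theta_{\alpha,n}$, plus a bounded combination of those coefficients. There are $R^{\sum_l(w_l-w_\alpha)_++o(1)}$ possible lattice points. Subtract $y^\alpha$ times the lattice point, and the same bounded combination of the $\Theta_{\alpha,l}$. The series stays admissible.

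What remains is an admissible series containing only terms of degree $k-1$. In its product with $\nabla P\circ\phi$, the coefficient of $y^\beta$ has order at most $w_1-w_\beta$. So the volume in question has order at most
\[
\sum_{|\alpha|\le k-2}\sum_{l=1}^n(w_l-w_\alpha)_++\sum_{|\beta|=k-1}(w_1-w_\beta).
\]
The gap $w_c-w_{c+1}$ occurs in $(w_l-w_\alpha)_+$ exactly when $l\le c$ and $\alpha$ involves only the last $b$ variables. The cost is therefore $Z$.
\end{proof}

We now add the costs. Since $A_{d,k}=A_{d-1,k}+A_{d,k-1}$,
\[
A_{d-1,k}\one_{c_j>0}+A_{d,k-1}c_j=A_{d,k}c_j-A_{d-1,k}c_{j+1},
\]
except at a repeat, where the left side is larger by $A_{d-1,k}\le A_{n-1,k}$. Also $c_j>0$ for at least $c-1$ indices $j\ge1$. By \eqref{costj} and Lemmas \ref{lem:zero} and \ref{lem:repeat}, the expected total cost is at most
\[
Ac+\Delta-\Gamma+2n-(c-1),\qquad\text{where}\quad\Delta=\frac{cb\,A_{n-1,k}}{s-n+1},\quad\Gamma=A_{n-1,k}-Z .
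\]
As $2s\ge A-1$, the inequality \eqref{goal} follows from
\begin{equation}\label{ineq4}
\Gamma>\Delta+2n+1 .
\end{equation}
If $c=1$ and $A$ is even, the last term $1$ may be omitted.

We have $A-A_{n-1,k}=A_{n,k-1}\ge2n-1$, so $\Delta\le2cb$. The number $\Gamma$ counts the monomials of degree at most $k-1$ in $n$ variables that either have degree at least $2$ in the first $c$ variables, or have degree at most $k-2$ and do not involve them. It increases with $k$. Its value for $k=4$ gives
\[
\Gamma\ge\binom{b+2}2+(b+1)\binom{c+1}2+\binom{c+2}3 .
\]
Since $\binom{c+1}2-2c-2\ge-3$, it follows that
\[
\Gamma-(2cb+2n+1)\ge\frac{(b-1)(b-2)}2+\binom{c+1}2+\binom{c+2}3-2c-1 .
\]
This is positive unless $c=1$ and $n\in\{2,3,4\}$. In these three cases, $2cb+2n+1=7,11,15$.
\begin{itemize}
\item If $k\ge5$, then $\Gamma\ge10,20,35$, and \eqref{ineq4} holds.
\item If $k=4$, then $A=20,35,56$, $\Gamma=6,10,15$ and $\Delta=\frac{10}9,\frac83,\frac{21}5$. The required inequalities are $6>\frac{10}9+4$, $10>\frac83+7$ and $15>\frac{21}5+8$.
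\end{itemize}
This completes the proof of Theorem \ref{thm:vol}, and hence of Theorem \ref{thm:multi}.

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection{Broad ellipsoids}
Let $F$ be bounded and $|f|\le\one_F$. Let $B$ be the closed unit ball. For an ellipsoid $K$, fix an affine map $\tau_K$ with $\tau_K(B)=K$. We say that $\varphi$ is \emph{adapted} to $K$ if it is supported in $K$ and $\|\varphi\circ\tau_K\|_{C^{n+1}}\le1$. Put
\[
M_K(P)=\sup_{\varphi\text{ adapted to }K}|E(f\varphi)(P)|,\qquad K^*=\{Q\in\PP:\operatorname{osc}_KQ\le1\}.
\]

Take a maximal $1$-separated set of ellipsoids for an affine invariant Riemannian metric, and dilate each by a large constant about its centre. By John's theorem, the resulting family $\KK$ has two properties.
\begin{enumerate}
\item[(a)] Every convex body $\Omega$ lies in some $K\in\KK$ with $|K|\lesssim|\Omega|$.
\item[(b)] For each $C$, only $O_C(1)$ members of $\KK$ satisfy $\Omega\subset CK$ and $|K|\le C|\Omega|$.
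\end{enumerate}
Given a finite collection of $s$-tuples of balls in $2B$, each in general position, define
\[
\Br_K(P)=\max_{(B_1,\dots,B_s)}\ \min_iM_{\tau_K(B_i)}(P)\lesssim|K| .
\]

\begin{lemma}\label{lem:broad}
For each $\epsilon\in(0,1)$ the collection can be chosen so that, for all $K\in\KK$,
\[
M_K(P)\lesssim_\epsilon\sup_{K'\in\KK}\big(|K|/|K'|\big)^\epsilon\Br_{K'}(P).
\]
\end{lemma}

\begin{proof}
Normalize $K=B$. Let $w$ be small, let $\rho$ be a small multiple of $w^n$, and fix a finite $\rho$-net of $B$. Choose net points $a_1,\dots,a_s$ successively. At each step, maximize $M_{B(a,2\rho)}(P)$ among the net points $a$ at distance at least $w$ from every flat spanned by at most $n$ earlier points. Any $n+1$ of the chosen points span a simplex of volume at least $w^n/n!$. So the balls $B(a_i,2\rho)$ are in general position. Our collection consists of all tuples of such balls in general position.

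Each flat spanned by at most $n$ of $a_1,\dots,a_{s-1}$ lies in a hyperplane $H_l$. Let $\zeta_l$ be a smooth function of the distance to $H_l$, equal to $1$ up to distance $3w$ and to $0$ beyond $4w$. For $\varphi$ adapted to $B$, write
\[
\varphi=\varphi\prod_l(1-\zeta_l)+\sum_{I\ne\emptyset}\pm\varphi\prod_{l\in I}\zeta_l .
\]
Split the first term by a partition of unity into the balls $B(a,2\rho)$. Every centre that occurs was eligible at the last step. So this term contributes at most $C_w\Br_K(P)$.

There are $O(1)$ other terms. Each is supported in a convex set of volume $O(w)$, the intersection of $B$ with some slabs. Enclose it in $K'\in\KK$ as in (a). Affine functions that are bounded on the convex set are bounded on $K'$. So the term is $O(1)$ times a function adapted to $K'$, uniformly in $w$. Thus
\[
M_K\le C_w\Br_K+C\sup_{|K'|\le Cw|K|}M_{K'} .
\]
Choose $w$ with $C(Cw)^\epsilon\le\frac12$ and iterate. The remainder tends to zero because $M_{K'}\le|K'|$.
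\end{proof}

Let $U(K,t)=\{\Br_K>t\}$. It is empty unless $t\lesssim|K|$.

\begin{lemma}\label{lem:count}
For $t,\kappa>0$,
\[
\sum_{K\in\KK,\ |K|\sim\kappa}|U(K,t)|\lesssim t^{-p_c}(t/\kappa)^\eta|F|^n .
\]
\end{lemma}

\begin{proof}
We may treat one tuple $(B_i)$ at a time. Put $\nu_i=|F\cap\tau_K(B_i)|$. If the level set is nonempty, then $t\le\nu_i\lesssim\kappa$ for all $i$. Rescale by $\tau_K$, expand the adapted functions in Fourier series, and apply Theorem \ref{thm:multi}. Since $2s\le A$,
\[
|U(K,t)|\lesssim\kappa^{-A}(\kappa/t)^{2s}\prod_{i=1}^s(\nu_i/\kappa)^\eta
\lesssim t^{-A-n}(t/\kappa)^\eta\prod_{i\in I}\nu_i
\]
for every set $I$ of $n$ indices. It remains to choose $I=I(K)$ so that $\sum_K\prod_{i\in I}\nu_i\lesssim|F|^n$.

Let $d(K)$ be the shortest semi-axis of $K$. Call $n$ points of $2K$ \emph{good for $K$} if the simplex $\Sigma$ they span has $(n-1)$-volume $|\Sigma|\ge c_0\kappa/d(K)$. Any points $x_i\in\tau_K(B_i)$, $1\le i\le n+1$, span a simplex of volume $\gtrsim\kappa$ and width $\lesssim d(K)$. So its largest facet is good if $c_0$ is small. Hence, for some $I$, the good tuples in $F^n$ have measure at least $\frac1{n+1}\prod_{i\in I}\nu_i$.

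If a tuple is good for $K$, then $3K$ contains $\Sigma+B(0,c_0\kappa/|\Sigma|)$. This convex body does not depend on $K$ and has volume $\gtrsim\kappa$. By (b), each tuple is good for $O(1)$ ellipsoids of volume $\sim\kappa$.
\end{proof}

\subsection{Orthogonality}
The next lemma uses $k\ge3$.

\begin{lemma}\label{lem:local}
Let $D\ge0$. If $h\in L^1$, $|h|\le1$ and $h=0$ on $DK$, then for some constant $c_1>0$,
\[
\int_{U(K,t)}|Eh|^2\lesssim\frac{|K|^2}{1+D}\,|U(K,c_1t)| .
\]
\end{lemma}

\begin{proof}
Multiplication by $e(Q)$ with $Q\in K^*$ preserves adapted functions up to a constant. So $U(K,t)+K^*\subset U(K,c_1t)$. By Fubini's theorem, it suffices to bound the average of $|Eh|^2$ over a translate of $K^*$ by $C|K|^2/(1+D)$.

Normalize $K=B$. Majorize $\one_{B^*}$ by a nonnegative Schwartz function whose Fourier transform is supported in the unit ball. The average is at most a constant times
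\[
\iint_{|\Phi(x)-\Phi(y)|\le1}|h(x)h(y)|\,dx\,dy .
\]
The linear and the degree $k$ components of $\Phi$ show that $|x-y|\lesssim(1+|x|)^{1-k}$ on this set. So the integral is at most a constant times
\[
\int_{|x|\ge D}(1+|x|)^{-n(k-1)}dx\lesssim(1+D)^{-1}. \qedhere
\]
\end{proof}

\begin{proposition}\label{prop:two}
There is $\gamma_1=\gamma_1(n,k)>0$ with the following property. If $F$ is bounded, $|f|\le\one_F$, $g\in L^1$ and $|g|\le\vartheta\le1$, then
\[
\big|\{|Ef|>1,\ |Eg|>1\}\big|\lesssim\vartheta^{\gamma_1}|F|^n .
\]
\end{proposition}

\begin{proof}
Let $\theta=\eta/(2p_c)$. Fix $\epsilon$ small in terms of $n$, $p_c$ and $\theta$. This is legitimate because $\eta$ does not depend on the balls. Put $G=\sup_{K\in\KK}\Br_K$, which is finite. If $\varphi$ is adapted to an ellipsoid of volume $\kappa'$, then Lemma \ref{lem:broad} and $\Br_{K'}\lesssim|K'|$ give
\begin{equation}\label{central}
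|E(f\varphi)|\lesssim\kappa'^{\,\epsilon}G^{1-\epsilon}.
\end{equation}
In particular $G>0$ wherever $Ef\ne0$.

For dyadic $t\lesssim\kappa$, let $\mathcal X(t,\kappa)$ be the set where $|Ef|>1$, $|Eg|>1$, $t<G\le2t$, and $\Br_K>t$ for some $K\in\KK$ with $|K|\sim\kappa$. These sets cover the set in the proposition. Put $\Lambda=\max(\kappa,1/t)\gtrsim1$. Lemma \ref{lem:local} with $h=g/\vartheta$ and $D=0$, together with Lemma \ref{lem:count}, gives
\begin{equation}\label{first}
|\mathcal X(t,\kappa)|\lesssim\vartheta^2\Lambda^{p_c+2}|F|^n .
\end{equation}
We claim that also
\begin{equation}\label{second}
|\mathcal X(t,\kappa)|\lesssim\Lambda^{-\eta/2}|F|^n .
\end{equation}
By \eqref{first} we may assume that $\Lambda$ is large. If $t\ge\Lambda^{-\theta}$, then $\Lambda=\kappa$, and \eqref{second} follows from Lemma \ref{lem:count}.

Suppose that $t<\Lambda^{-\theta}$, and put $D=\Lambda^{p_c+3}$. For each $K$ with $|K|\sim\kappa$, let $\varphi_K$ be a standard cutoff equal to $1$ on $DK$ and supported in $2DK$. On $\mathcal X(t,\kappa)$, \eqref{central} gives
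\[
|E(f\varphi_K)|\lesssim(D^n\kappa)^\epsilon t^{1-\epsilon}\le\Lambda^{-\theta/2}.
\]
So $|E(f(1-\varphi_K))|>\frac12$ there. Lemmas \ref{lem:local} and \ref{lem:count} give
\[
|\mathcal X(t,\kappa)|\lesssim\kappa^2D^{-1}t^{-p_c}|F|^n\le\Lambda^{-1}|F|^n .
\]
This proves \eqref{second}. There are $O(\log(2+\Lambda))$ pairs $(t,\kappa)$ for each $\Lambda$. Summing the smaller of the bounds \eqref{first} and \eqref{second} proves the proposition.
\end{proof}

\subsection{Conclusion}
By homogeneity and density, it suffices to bound $|\{|Ef|>1\}|$ for a simple function $f$ of bounded support. Let
\[
F_j=\{2^{j-1}<|f|\le2^j\},\qquad f_j=f\one_{F_j},\qquad\alpha_j=2^{jp_c}|F_j|^n .
\]
Then $\sum_j\alpha_j\sim\|f\|_{L^{q_c,p_c}}^{p_c}$. For $j\le j'$ and $t>0$, dilate $\R^n$ by the volume factor $t2^{-j'}$ and apply Proposition \ref{prop:two}. This gives
\[
\big|\{|Ef_j|>t,\ |Ef_{j'}|>t\}\big|\lesssim2^{-\gamma_1(j'-j)}t^{-p_c}\alpha_{j'} .
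\]
Put $t_l=c_2\,2^{-\gamma_1|l|/(2p_c)}$, with $c_2$ chosen so that $\sum_{l\in\mathbb Z}t_l=1$. Suppose that $|Ef(P)|>1$, and let $j_0$ maximize $|Ef_j(P)|$. Then $|Ef_j(P)|>t_{j-j_0}$ for some $j$, and the same lower bound holds for $|Ef_{j_0}(P)|$. Therefore
\[
|\{|Ef|>1\}|\lesssim\sum_{j\le j'}2^{-\gamma_1(j'-j)/2}\alpha_{j'}\lesssim\|f\|_{L^{q_c,p_c}}^{p_c}.
\]
This is the estimate in Theorem \ref{thm:main}. It gives the upper bound in Corollary \ref{cor}. Marcinkiewicz interpolation with the trivial $L^1\to L^\infty$ bound gives the estimate on $\R^n$ for $p>p_c$ and $1/q+A/p=1$, because $q\le p$ there. H\"older's inequality then gives the sufficiency in Theorem \ref{thm:range}.

\subsection{Sharpness}
Testing \eqref{ext} on small cubes shows that $1/q+A/p\le1$ is necessary. For the lower bound in Corollary \ref{cor} we use the rotated slabs of \cite{BGZZ,BS}.

Write $x=(x',x_n)$. Let $\ell(x)=x_n-\beta\cdot x'-\beta_0$ with $|\beta|$ and $|\beta_0-\frac12|$ small. Consider
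\[
P(x)=Q(x',\ell(x)/\delta),
\]
where $Q(x',u)$ lies in a small fixed neighbourhood of $u^k$ in $\PP$. For fixed $\ell$, these $P$ form a set of measure $\sim\delta^{-A}$.

Change variables from $x_n$ to $u$. By van der Corput's lemma, the range $|u|>u_0$ contributes $O(\delta u_0^{1-k})$ to $E\one_{[0,1]^n}(P)$. On $|u|\le u_0$ the phase is close to $u^k$. Since $\int_\R e(u^k)\,du\ne0$, we obtain $|E\one_{[0,1]^n}(P)|\gtrsim\delta$.

The quotient $\partial_n^{k-1}P/\partial_n^kP$ determines $\ell$ up to $O(\delta)$. So we can choose $\sim\delta^{-n}$ functions $\ell$ whose sets are disjoint. This proves Corollary \ref{cor}. It follows that $E\one_{[0,1]^n}$ lies in no $L^p$ with $p\le p_c$, and in no $L^{p_c,r}$ with $r<\infty$. Theorem \ref{thm:range} is now proved.

Finally, let $f_j$ be the $L^{q_c}$-normalized indicator function of $[0,2^j]^n$, for $1\le j\le j_1$. By scaling, $|\{|Ef_j|>\lambda\}|\gtrsim\lambda^{-p_c}$ for all these $j$ if $\lambda$ is small. Each $Ef_j$ vanishes at infinity, and multiplying $f_j$ by $e(P_j)$ translates it. If the $P_j$ are far apart, then $f=\sum_je(P_j)f_j$ satisfies
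\[
\|Ef\|_{L^{p_c,\infty}}\gtrsim j_1^{1/p_c},\qquad\|f\|_{L^{q_c,r}}\lesssim j_1^{1/r}.
\]
Hence $r\le p_c$ is necessary. This completes the proof of Theorem \ref{thm:main}.

\end{document}
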